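\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\newtheorem{theorem}{{\bf Theorem}}[section]
\newtheorem{conjecture}[theorem]{{\bf Conjecture}}
\newtheorem{corollary}[theorem]{{\bf Corollary}}
\newtheorem{definition}[theorem]{{\bf Definition}}
\newtheorem{example}[theorem]{{\bf Example}}
\newtheorem{lemma}[theorem]{{\bf Lemma}}
\newtheorem{proposition}[theorem]{{\bf Proposition}}
\newtheorem{remark}[theorem]{{\bf Remark}}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tw}{\mathbin{\widetilde{\times}}}

\begin{document}

\title{Existence and non-minimality of tight triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
K\"uhnel and Lutz conjectured that every tight triangulation of a closed manifold is strongly minimal. This is known
in dimensions at most three. We show that it is false in every dimension $d\geq 4$: a tight triangulation can have
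more vertices than another triangulation of the same manifold, by a constant factor. In dimension four both
triangulations can be tight.

We also prove that, for each $d\geq 3$ and all large $n$ such that $\binom{d+2}{2}$ divides $\binom{n-d-1}{2}$, there
are $n$-vertex tight, stacked, closed $d$-manifolds, both orientable and non-orientable. In consequence, the closed
3-manifolds which admit a tight triangulation are determined up to finitely many exceptions.
\end{abstract}

\noindent {\small {\em MSC 2020\,:} 57Q15, 05E45, 05C51.}

\section{Introduction}

Simplicial complexes are finite throughout. We write $X[A]$ for the subcomplex of $X$ induced on a vertex set $A$, and
$f_i(X)$ for the number of $i$-faces of $X$. A complex is {\em $j$-neighbourly} if every $j$ of its vertices form a
face, and {\em neighbourly} if it is 2-neighbourly. The following notion is due to K\"uhnel \cite{Ku}.

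\begin{definition}
{\rm Let $\FF$ be a field. A connected simplicial complex $X$ is {\em $\FF$-tight} if
$H_\ast(X[A];\FF)\to H_\ast(X;\FF)$ is injective for every set $A$ of vertices.}
\end{definition}

A complex $X$ is {\em strongly minimal} if $f_i(X)\leq f_i(Y)$ for all $i$ and all triangulations $Y$ of the space
$|X|$. Much of the work on tightness has been guided by a conjecture from \cite{KL}.

\begin{conjecture}[K\"uhnel-Lutz]\label{conj:KL}
A closed, triangulated manifold which is tight with respect to some field is strongly minimal.
\end{conjecture}

A closed triangulated manifold is {\em stacked} if it bounds a triangulated manifold with no interior face of
codimension two or more. Bagchi and Datta \cite{BD} proved Conjecture \ref{conj:KL} for manifolds whose vertex links are
stacked spheres. Bagchi, Datta and Spreer then settled dimension three, in \cite{BDS1} for odd characteristic and in
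\cite{BDS2} for all fields. We write $S^{d-1}\tw S^1$ for the non-orientable $S^{d-1}$-bundle over the circle.

\begin{proposition}[Bagchi-Datta-Spreer]\label{prop:BDS}
A closed, triangulated $3$-manifold is $\FF$-tight if and only if it is $\FF$-orientable, neighbourly and stacked. In
that case it triangulates $S^3$, $(S^2\times S^1)^{\#\beta}$ or $(S^2\tw S^1)^{\#\beta}$, where $80\beta+1$ is a perfect
square. Conjecture $\ref{conj:KL}$ holds in dimensions $\leq 3$.
\end{proposition}

This leaves two questions. Does the conjecture hold in higher dimensions? And which of the listed manifolds actually have
tight triangulations? On the second question, Datta and Singh \cite{DS} and Burton, Datta, Singh and Spreer \cite{BDSS}
gave constructions with cyclic symmetry. These produce finitely many examples in each dimension, and it is noted in
\cite{BDSS} that no infinite family was known in any fixed dimension $d\geq 3$. In dimension three, examples for all
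$n\equiv 9 \pmod{20}$ are conjectured in \cite[Conjecture 1.11]{BDS1}, and \cite{BDS2} asks whether
$(S^2\times S^1)^{\#\beta}$ has a tight triangulation for even one $\beta\geq 1$.

Our first main result (Theorem \ref{thm:exist}) is that, for every $d\geq 3$ and every large $n$ with
$\binom{d+2}{2}\mid\binom{n-d-1}{2}$, there are orientable and non-orientable $n$-vertex tight, stacked $d$-manifolds. So
all but finitely many of the manifolds in Proposition \ref{prop:BDS} do occur. This answers the question of \cite{BDS2},
and proves the conjecture of \cite{BDS1} for large $n$. We do not determine the finitely many exceptions.

Our second main result (Theorem \ref{thm:main}) is that Conjecture \ref{conj:KL} is false in every dimension $d\geq 4$,
even if one asks only for the minimum number of vertices. Thus the conjecture holds in dimension $d$ if and only if
$d\leq 3$.

Both results rest on Theorem \ref{thm:complete}, which makes connected sums neighbourly by adding handles. Its proof, in
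Section 3, follows the scheme of a random reserve and an absorber for all its subgraphs, due to Delcourt and Postle
\cite{DP}. It uses a decomposition theorem and the idea of switches from Glock, K\"uhn, Lo, Montgomery and Osthus
\cite{GKLMO}. Absorption was applied to a different extremal problem on simplicial complexes in \cite{GPRS}. The handles
we use correspond to the radial paths of \cite{BDSS}. Section 4 treats stacked manifolds. In Section 5 we construct, in
each dimension $d\geq 5$, a summand which is compatible with tightness but is not stacked. In Section 6 we show that a
connected sum of seven copies of it can be triangulated more economically than by the obvious method, and deduce the
counterexamples. Dimension four needs only Sections 2 and 3, two classical triangulations and Freedman's theorem.

\section{Preliminaries on handles and tight triangulations}

All manifolds that we construct are combinatorial manifolds. Fix $d\geq 3$ and put
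\[
k=d+1,\qquad h=\binom{d+2}{2},\qquad g_2(X)=f_1(X)-kf_0(X)+h
\]
for a closed $d$-manifold $X$. Then
\begin{equation}\label{eq:nonedges}
\#\{\text{non-edges of }X\}=\binom{f_0(X)-k}{2}-g_2(X).
\end{equation}
Suppose we identify two disjoint facets of a closed manifold by a bijection which moves every vertex to distance at least
three, and then delete the identified facet. This is a {\em connected sum} if the facets lie in different components, and
a {\em handle addition} otherwise. The number $g_2$ is additive under connected sums, and increases by $h$ under a handle
addition. The boundary $S^d_{d+2}$ of the simplex has $g_2=0$.

\begin{lemma}\label{lem:dual}
Let $X$ be a connected, closed, $\FF$-orientable $d$-manifold, and let $A,B$ partition its vertex set. Then
$H_i(X[A];\FF)\to H_i(X;\FF)$ is injective if and only if $H_{d-1-i}(X[B];\FF)\to H_{d-1-i}(X;\FF)$ is injective.
\end{lemma}

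\begin{proof}
The first map is injective if and only if $H_{i+1}(X)\to H_{i+1}(X,X[A])$ is onto. By Poincar\'e-Lefschetz duality the
latter is the restriction $H^{d-1-i}(X)\to H^{d-1-i}(X[B])$.
\end{proof}

\begin{definition}
{\rm A closed $d$-manifold $X$, not necessarily connected, is {\em semi-tight} if $H_i(X[A];\FF)\to H_i(X;\FF)$ is
injective for all fields $\FF$, all vertex sets $A$ and $1\leq i\leq d-2$.}
\end{definition}

Clearly $S^d_{d+2}$ is semi-tight. Part (a) below is a counterpart of the additivity of the sigma vector
\cite{BDS1,CSS}.

\begin{lemma}\label{lem:semi}
{\rm (a)} Disjoint unions, connected sums and handle additions preserve semi-tightness.
{\rm (b)} A neighbourly, $\FF$-orientable, semi-tight manifold is $\FF$-tight.
\end{lemma}

\begin{proof}
(a) Disjoint unions are clear. Let $X$ arise from a semi-tight $\tilde X$ by identifying two facets to a set $\alpha$.
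Retaining $\alpha$ as a face does not affect homology in degrees $\leq d-2$, so we retain it. Let $\tilde A$ be the
preimage of $A$. If $A\cap\alpha=\emptyset$ then $X[A]=\tilde X[\tilde A]$. Otherwise $X[A]$ arises from
$\tilde X[\tilde A]$ by identifying two disjoint simplices, which up to homotopy attaches an arc. Hence
$H_i(X[A])=H_i(\tilde X[\tilde A])$ for $i\geq 2$, and there is an exact sequence
\[
0\to H_1(\tilde X[\tilde A])\to H_1(X[A])\to E_A,
\]
where $E_A=\FF$ if $A$ meets $\alpha$ and $E_A=0$ otherwise. These are natural in $A$, and $E_A$ injects into the
corresponding group for the full vertex set. The claim follows.

(b) Injectivity in degree $0$ follows from neighbourliness, and then in degree $d-1$ from Lemma \ref{lem:dual}. In degree
$d$ it is automatic.
\end{proof}

Let $X$ and $Y$ be connected closed $d$-manifolds. Suppose that the vertex set of $Y$ is the disjoint union of facets
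$\alpha_1,\dots,\alpha_r$ of $Y$, that these are also facets of $X$, and that no edge of $Y$ between different
$\alpha_i$'s is an edge of $X$. Then $(X\cup Y)\setminus\{\alpha_1,\dots,\alpha_r\}$ is obtained from the disjoint union
of $X$ and $Y$ by one connected sum and $r-1$ handle additions. We say that $Y$ is {\em attached} to $X$. No vertex is
added. If $X$ and $Y$ are oriented and induce opposite orientations on each $\alpha_i$, the result is oriented.

We mostly use the following case. Let $\alpha=(a_1,\dots,a_k)$ and $\beta=(b_1,\dots,b_k)$ be disjoint ordered facets of
$X$ such that the $h$ pairs
\begin{equation}\label{eq:half}
a_ib_j,\qquad 1\leq j\leq i\leq k,
\end{equation}
are non-edges. The sets $\{a_i,\dots,a_k,b_1,\dots,b_i\}$, $1\leq i\leq k$, are the facets of the staircase triangulation
of a prism. Its boundary is a connected sum of copies of $S^d_{d+2}$, and attaching it to $X$ is called {\em adding a
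tube}. The new edges are exactly the pairs \eqref{eq:half}. The only facets destroyed are $\alpha$ and $\beta$, and among
the new facets are
\begin{equation}\label{eq:new}
(\alpha\setminus a_k)\cup b_1,\qquad (\beta\setminus b_1)\cup a_k,\qquad (\beta\setminus b_2)\cup a_k .
\end{equation}
If $X$ is oriented, the tube respects the orientation precisely when one of the two orderings is positive and the other
negative. Since $k\geq 4$, this can be arranged with $a_k$ and $b_1$ prescribed. The facets \eqref{eq:new} then inherit
their orientations from $\alpha$ and $\beta$ by substituting the new vertex for the old one. Unless stated otherwise,
tubes respect the orientation.

\section{Neighbourly completions}

We need the following special case of \cite[Corollary 1.6]{GKLMO}.

\begin{proposition}[Glock-K\"uhn-Lo-Montgomery-Osthus]\label{prop:dec}
For each $\chi$ there is $\theta>0$ with the following property. Let $F$ be a graph with no isolated vertex, with
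chromatic number at most $\chi$, and whose degrees have greatest common divisor $1$. If $n$ is large in terms of $F$, then
every $n$-vertex graph of minimum degree at least $(1-\theta)n$, whose number of edges is a multiple of that of $F$, is an
edge-disjoint union of copies of $F$.
\end{proposition}

In this section $n$ is large, and $X$ is an oriented, connected, closed $d$-manifold on $n$ vertices. A {\em system of
homes} is a choice of distinct facets $H(v)\ni v$, one for each vertex $v$, such that no vertex lies in more than
$2\sqrt n$ of them. A {\em pool} is a family of facets which are not homes.

\begin{lemma}\label{lem:pool}
There is $c=c(d)>0$ such that, for all small $\eta>0$ and large $n$, adding tubes to an $n$-vertex stacked sphere gives a
manifold $X_1$ of maximum degree at most $2k\eta n$, with a system of homes and two disjoint pools
$\mathcal P_1,\mathcal P_2$. Each pool has at least $c\eta n^2$ members, and each vertex lies in at most $\eta n$ members
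of $\mathcal P_1\cup\mathcal P_2$.
\end{lemma}

\begin{proof}
Start with the boundary of the ball with facets $\{i,\dots,i+k\}$, $1\leq i\leq n-k$. It has maximum degree $2k$ and at
least $2n$ facets. Each vertex lies in at least $k$ facets, so Hall's theorem provides homes. As the degrees are bounded,
the other facets include a family $\mathcal M$ of at least $c'n$ pairwise disjoint ones, where $c'=c'(d)>0$.

We perform $\lfloor\eta n\rfloor$ rounds. While the degrees are at most $2k\eta n$, a member of $\mathcal M$ is joined by
an edge to at most $2k^2\eta n$ others. So we can choose $c'n/3$ disjoint pairs of members, with no edge between the two
members of a pair. Add a tube for each pair. In $\mathcal M$, replace the pair by the first two facets in \eqref{eq:new},
and set the third facet aside. The members of $\mathcal M$ remain disjoint. In one round a vertex gains at most $k$
neighbours and lies in at most one facet set aside. Finally, divide the facets set aside into two nearly equal pools.
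\end{proof}

Let $\Gamma$ be a graph consisting of non-edges of $X$. We call $\Gamma$ {\em $p$-rich} for a pool $\mathcal P$ if, for
each set $W$ of at most $2k^2$ vertices, there are at least $pn^2$ members of $\mathcal P$ whose vertices are all joined in
$\Gamma$ to all vertices of $W$. The next lemma creates facets in prescribed places.

\begin{lemma}\label{lem:ports}
Given $p,\delta>0$ there is $\gamma>0$ such that the following holds for large $n$. Let $X$ have a system of homes and a
pool $\mathcal P$, with each vertex in at most $n$ members of $\mathcal P$, and let $\Gamma$ be $p$-rich for $\mathcal P$.
Let $\mathcal S$ be a family of $2$-sets and oriented $k$-sets, with each vertex in at most $\gamma n$ of them. Suppose
that each pair inside a member of $\mathcal S$ lies in no other member, and is an edge of neither $X$ nor $\Gamma$. Then
tubes can be added so that
\begin{enumerate}[{\rm (a)}]
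\item the new edges are the pairs inside members of $\mathcal S$ and a subgraph of $\Gamma$ of maximum degree at most
$\delta n$;
\item each $k$-set in $\mathcal S$ becomes a facet with the given orientation;
\item only homes and members of $\mathcal P$ are destroyed among the facets of $X$, and the result has a system of homes,
each of which is an old home or a new facet outside $\mathcal S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the sets $S=\{x_1,\dots,x_r\}\in\mathcal S$ one at a time. Call a vertex {\em tired} if it lies in at least
$\sqrt\gamma\,n$ of the members of $\mathcal P$ used so far, or in at least $\sqrt n$ current homes. Choose unused
$\beta_1,\dots,\beta_r\in\mathcal P$ without tired vertices, such that $\beta_j$ is completely joined by unused edges of
$\Gamma$ to
\[
W_j=H(x_1)\cup\dots\cup H(x_r)\cup\beta_1\cup\dots\cup\beta_{j-1}.
\]
We check below that this is possible.

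For each $j$ add a tube between $H(x_j)$ and $\beta_j$, with $a_k=x_j$. By \eqref{eq:new} this creates two facets
consisting of $x_j$ and $k-1$ vertices of $\beta_j$. One becomes the new home of $x_j$; call the other $\varphi_j$. Now put
$\alpha=\varphi_1$. For $j=2,\dots,r$, add a tube between $\alpha$ and $\varphi_j$, with $b_1=x_j$ and
$a_k\in\alpha\setminus S$, and replace $\alpha$ by $(\alpha\setminus a_k)\cup x_j$. This tube creates the edges $x_ix_j$,
$i<j$, and otherwise only edges of $\Gamma$. No edge is used twice; note here that $x_i\notin H(x_j)$ for $i\neq j$, since
$x_ix_j$ was a non-edge. If $r=k$ then finally $\alpha=S$. The order in which the $k-1$ vertices of
$\varphi_1\setminus x_1$ are replaced is arbitrary, so either orientation of $S$ can be obtained.

At most $\gamma n^2$ members of $\mathcal P$ are ever used. So there are at most $k\sqrt\gamma\,n+k\sqrt n$ tired
vertices, and no vertex ever lies in more than $2\sqrt n$ homes. A vertex takes part in at most $k$ tubes for each $S$
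containing it, at most $k+1$ tubes for each chosen $\beta_j$ containing it, and one tube for each original home containing
it. Thus the used part of $\Gamma$ has maximum degree $O(\sqrt\gamma\,n)$, with a constant depending only on $k$. It
follows that only $O(\sqrt\gamma\,n^2)$ of the $pn^2$ candidates for $\beta_j$ are excluded. For small $\gamma$ the process
therefore succeeds, and (a) holds.
\end{proof}

A {\em scheme} is a graph with a family of edge-disjoint oriented $k$-cliques, its {\em ports}. The edges outside the
ports are {\em free}. The scheme is {\em installed} in $X$ if its ports are facets of $X$, with the given orientations, and
its free edges are non-edges of $X$. We say that the scheme {\em fills} a set of pairs if, whenever it is installed and
these pairs are non-edges, some sequence of tubes adds exactly these pairs and destroys no facet of $X$ other than ports.

\begin{lemma}\label{lem:F}
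For each $t\geq 1$ there is a scheme $F$ which fills its free edges, whose ports partition its vertex set, and which has
minimum degree at least $t$, chromatic number at most $2k$, and degrees with greatest common divisor $1$.
\end{lemma}

\begin{proof}
We construct schemes $F_t$, properly coloured by $\{1,\dots,k\}\times\{0,1\}$. After the tubes of $F_t$ have been added,
its vertex set will be partitioned into {\em final} facets, on each of which the first coordinate of the colour takes all
$k$ values. Let $F_0$ be a single port. To get $F_{t+1}$, take two disjoint copies of $F_t$ and switch the second
coordinate of the colours in one of them. Join each final facet $\alpha$ of the first copy to its twin $\beta$ by a tube
in which $b_1$ is the twin of $a_k$. The colouring remains proper, the first two facets in \eqref{eq:new} serve as final
facets, and every degree increases.

Obtain $F_t'$ from $F_t$ by interchanging $a_1$ with $a_2$, and $b_1$ with $b_2$, in one tube of the last stage. This
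respects the orientation and the colouring, and raises the degree of $a_1$ by one. Let $F$ be the disjoint union of $F_t$
and $F_t'$.
\end{proof}

\begin{lemma}\label{lem:absorber}
Let $E$ be a set of $h$ pairs. There is a scheme $A_E$, of size bounded in terms of $d$, in which the ends of the pairs in
$E$ form an independent set, and which fills both its set of free edges and the union of that set with $E$.
\end{lemma}

\begin{proof}
Let $xy$ and $x'y'$ be disjoint pairs. Take new vertices $a_3,\dots,a_k,b_3,\dots,b_k$, a positive port
$(x',x,a_3,\dots,a_k)$ and a negative port $(y,y',b_3,\dots,b_k)$. The tube with these orderings adds $xy$ but not $x'y'$.
Interchanging the first two entries in both orderings gives a tube which also respects the orientation. It adds $x'y'$ but
not $xy$, and its other $h-1$ edges are the same as before. We call these two ports and $h-1$ edges a {\em switch} between
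$xy$ and $x'y'$.

Let $E=\{e_1,\dots,e_h\}$. The scheme $A_E$ consists of two ports $\alpha,\beta$ on new vertices, the edges
$e_1'',\dots,e_h''$ of a tube between them, disjoint edges $e_1',\dots,e_h'$ on further new vertices, and switches between
$e_i$ and $e_i'$ and between $e_i'$ and $e_i''$ for all $i$. Every edge of a switch contains an end of the relevant $e_i'$
or a vertex private to the switch, so all these edges are distinct. To fill just the free edges, let the two switches for
$i$ add $e_i'$ and $e_i''$. To fill $E$ as well, let them add $e_i$ and $e_i'$, and add the tube between $\alpha$ and
$\beta$.
\end{proof}

\begin{theorem}\label{thm:complete}
Let $d\geq 3$, and let $Y$ be an oriented, connected, closed combinatorial $d$-manifold. There are $\varepsilon>0$ and
$n_0$ such that, for all $n\geq n_0$ and $0\leq\ell\leq\varepsilon n^2$, there is an $n$-vertex triangulation $X$ of
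\[
|Y|^{\#\ell}\,\#\,(S^{d-1}\times S^1)^{\#\beta},\qquad
\beta=\left\lfloor\frac{\binom{n-d-1}{2}-\ell g_2(Y)}{h}\right\rfloor,
\]
which is obtained from $\ell$ copies of $Y$ and copies of $S^d_{d+2}$ by connected sums and $\beta$ handle additions. If
$h$ divides $\binom{n-d-1}{2}-\ell g_2(Y)$, then $X$ is neighbourly. If $\ell=0$, then $X$ is obtained from a stacked sphere
by adding tubes, and the same holds with $S^{d-1}\tw S^1$ in place of $S^{d-1}\times S^1$.
\end{theorem}

\begin{proof}
We may assume that the vertex set of $Y$ is partitioned into facets. Indeed, for each original vertex $v$, subdivide a
facet through $v$ by a new vertex, and repeat this $k-1$ times in all, always in a facet containing $v$ and the vertices
just added. Each subdivision is a connected sum with $S^d_{d+2}$. We regard the graph of $Y$ as a scheme whose ports are
these facets, with orientations reversed.

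Choose $\eta$ small in terms of $d$ and $Y$, and then $\varepsilon$ small in terms of $\eta$. Take $X_1$, $\mathcal P_1$,
$\mathcal P_2$ from Lemma \ref{lem:pool}. Suppose that $\Gamma$ is a graph of non-edges whose complement has maximum degree
at most $3k\eta n$. For a given $W$, at most $2k^2(3k\eta n+1)\eta n$ members of a pool fail to be completely joined to $W$
in $\Gamma$. Hence
\begin{equation}\label{eq:rich}
\text{every such $\Gamma$ is $(c\eta/2)$-rich for both pools.}
\end{equation}

\smallskip\noindent{\em Step 1: the reserve.} Let $R$ contain each non-edge of $X_1$ independently with probability
$\varepsilon$. Fix a set $W$ of at most $2k^2$ vertices. By \eqref{eq:rich}, the expected number of members of
$\mathcal P_2$ completely joined to $W$ in $R$ is at least $2pn^2$, where $p=\varepsilon^{2k^3}c\eta/4$. Changing the edges
between $W$ and one other vertex changes this number by at most $n$. By the bounded differences inequality, it is less than
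$pn^2$ with probability at most $\exp(-2p^2n)$. Using also Chernoff's bound, we can fix $R$ which is $p$-rich for
$\mathcal P_2$ and has maximum degree at most $2\varepsilon n$. List its edges as $e_1,\dots,e_M$.

\smallskip\noindent{\em Step 2: the absorbers.} We use a greedy observation. Suppose we are given at most $\gamma n^2$
graphs on at most $s$ vertices, each with an independent set of roots already placed, and that no vertex is a root of more
than $\gamma n$ of them. If $\gamma$ is small in terms of $s$, they can be embedded edge-disjointly, avoiding any given
graph of maximum degree $n/(4s)$, with each vertex in at most $2\sqrt\gamma\,n$ of them. Indeed, place the non-roots one at
a time. Avoid the at most $s\sqrt\gamma\,n$ vertices already used $\sqrt\gamma\,n$ times as non-roots, and the at most
$n/4+2s^2\sqrt\gamma\,n+s$ vertices which are placed already in the current graph or joined to such a vertex by a forbidden
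or used edge.

First embed in this way, avoiding $X_1$ and $R$, $\ell$ copies of the graph of $Y$ and matchings $C_1,\dots,C_{M+1}$ with
$h$ edges each. Each vertex is used $O(\sqrt\varepsilon\,n)$ times. Next, for every $i\leq M$ and every $h$-subset $E$ of
$C_i\cup\{e_i\}\cup C_{i+1}$, embed a copy of $A_E$ rooted at the ends of $E$, avoiding all previous edges. Each vertex is
used $O(\varepsilon^{1/4}n)$ times.

Let $\Gamma$ consist of the non-edges of $X_1$ outside $R$ and outside all these graphs. By \eqref{eq:rich}, Lemma
\ref{lem:ports} applies to $\Gamma$ and $\mathcal P_1$, with $\delta=\eta$ and with $\mathcal S$ the family of all ports of
the embedded schemes. This installs the schemes. Attach the $\ell$ copies of $Y$.

\smallskip\noindent{\em Step 3: the bulk.} The unused edges of $\Gamma$ form a graph $G$ of minimum degree at least
$(1-5k\eta)n$. Let $\gamma$ be given by Lemma \ref{lem:ports} for the value $p$ of Step 1 and $\delta=1$. Take $F$ from
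Lemma \ref{lem:F} with $t\geq 2/\gamma$. The chromatic number of $F$ is at most $2k$ whatever $t$ is. So, by the choice of
$\eta$ and Proposition \ref{prop:dec}, $G$ is the edge-disjoint union of copies of $F$ and a bounded number of single
edges. Each vertex lies in at most $n/t$ copies. Apply Lemma \ref{lem:ports} to $R$ and $\mathcal P_2$, with $\mathcal S$
consisting of the ports of these copies and the single edges. Then fill the free edges of all the copies. Now all of $G$
has been added, along with part of $R$.

\smallskip\noindent{\em Step 4: absorption.} The remaining non-edges are the free edges of the schemes $A_E$, the edges of
the $C_i$, and some of the $e_i$. List the last two kinds in the order $C_1,e_1,C_2,e_2,\dots,C_{M+1}$, omitting those
$e_i$ which have already been added. Cut the list into consecutive blocks of length $h$ and a remainder of length less than
$h$. Since $\#C_i=h$, each block $E$ lies in some $C_i\cup\{e_i\}\cup C_{i+1}$, and so has its own scheme $A_E$. Use it to
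fill $E$ together with its free edges. Let every other scheme $A_E$ fill only its free edges.

The resulting oriented manifold $X$ has fewer than $h$ non-edges. If $\beta$ handle additions were made, then
$g_2(X)=\ell g_2(Y)+h\beta$. Now \eqref{eq:nonedges} gives the value of $\beta$ and the assertion on neighbourliness.

For the non-orientable version, begin the proof of Lemma \ref{lem:pool} by adding a tube between $\{1,\dots,k\}$ and
$\{n-k+1,\dots,n\}$ which does not respect the orientation. Then drop all requirements on orientations.
\end{proof}

\section{Stacked manifolds}

\begin{theorem}\label{thm:exist}
Let $d\geq 3$, let $n$ be sufficiently large, and suppose that $\beta=\binom{n-d-1}{2}/\binom{d+2}{2}$ is an integer. Then
$(S^{d-1}\times S^1)^{\#\beta}$ has an $n$-vertex stacked triangulation which is tight with respect to every field, and
$(S^{d-1}\tw S^1)^{\#\beta}$ has one which is $\ZZ_2$-tight.
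\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:complete} with $Y=S^d_{d+2}$ and $\ell=0$, and then Lemma \ref{lem:semi}. The triangulation bounds
the union of the initial ball and the prisms, so it is stacked.
\end{proof}

\begin{corollary}
With finitely many exceptions, a closed $3$-manifold admits a triangulation which is tight with respect to some field if
and only if it is $S^3$, $(S^2\times S^1)^{\#\beta}$ or $(S^2\tw S^1)^{\#\beta}$, with $80\beta+1$ a perfect square.
\end{corollary}

\begin{proof}
Necessity is part of Proposition \ref{prop:BDS}. Conversely, the integer $n=(9+\sqrt{80\beta+1})/2$ satisfies
$\binom{n-4}{2}=10\beta$, and Theorem \ref{thm:exist} applies.
\end{proof}

\begin{corollary}
Let $d\geq 3$ and let $\beta$ be sufficiently large. For both $(S^{d-1}\times S^1)^{\#\beta}$ and
$(S^{d-1}\tw S^1)^{\#\beta}$, the minimum number of vertices of a triangulation is the least $n>d+1$ with
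$\binom{n-d-1}{2}\geq\binom{d+2}{2}\beta$.
\end{corollary}

\begin{proof}
Novik and Swartz \cite[Theorem 5.2]{NS} proved that $g_2(X)\geq h\beta_1(X;\ZZ_2)$ for every connected, closed,
triangulated $d$-manifold $X$ with $d\geq 3$. With \eqref{eq:nonedges}, this gives the lower bound. For the upper bound,
stop the construction of Theorem \ref{thm:complete}, with $\ell=0$, after $\beta$ tubes.
\end{proof}

\section{Semi-tight manifolds which are not stacked}

We now construct manifolds with boundary from their complexes of interior dual cells. In \cite{DS} the dual complex is a
graph; here it is a 2-sphere.

\begin{definition}
{\rm A {\em labelling of level $D$} of a regular cell complex $Q$ of dimension two assigns to each cell $c$ a set
$\lambda(c)$ of size $D+1-\dim c$. We require that $\lambda(c)\subset\lambda(c')$ when $c'$ lies in the boundary of $c$,
and that edges with a common end have distinct labels. Let $\Delta(Q)$ be the simplicial complex generated by the labels.
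For a set $\sigma$, let $Q_\sigma$ be the subcomplex of cells whose labels contain $\sigma$.}
\end{definition}

An edge at a vertex with label $\varphi$ {\em drops} $x$ if its label is $\varphi\setminus x$. If $Q$ is a 2-sphere with
$z_0$ vertices and $z_2$ two-cells, then Euler's formula gives
\begin{equation}\label{eq:N}
N_j:=\sum_{\#\sigma=j}\chi(Q_\sigma)=\sum_c(-1)^{\dim c}\binom{\#\lambda(c)}{j}
=2\binom Dj+z_0\binom D{j-1}-z_2\binom{D-1}{j-1}.
\end{equation}
In particular, if $z_0=z_2=D^2-e$, then
\begin{equation}\label{eq:N2}
N_1=2D,\qquad N_2=\binom{2D}{2}-e,\qquad N_3=\binom{2D}{3}-e(D-1).
\end{equation}

\begin{lemma}\label{lem:crit}
Let $Q$ be a labelled $2$-sphere of level $D\geq 4$, and let $\Delta=\Delta(Q)$. Suppose that
\begin{enumerate}[{\rm (i)}]
\item $Q_x$ is connected for every vertex $x$ of $\Delta$;
\item any two vertices of $\Delta$ are both absent from the label of some cell;
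\item $f_0(\Delta)=N_1$, $f_1(\Delta)\geq N_2$ and $f_2(\Delta)\geq N_3$.
\end{enumerate}
Then $Q_\sigma$ is collapsible for every non-empty face $\sigma$, and $\Delta$ is a combinatorial $D$-manifold with
boundary. Moreover $\lambda$ is an inclusion reversing bijection from the cells of $Q$ to the interior faces of $\Delta$.
\end{lemma}

\begin{proof}
Each $Q_x$ is a connected proper subcomplex of $S^2$, so $\chi(Q_x)\leq 1$. As $f_0(\Delta)=N_1$, equality holds, and $Q_x$
is acyclic. By Alexander duality its complement is connected. These complements meet pairwise by (ii). So, for every
non-empty face $\sigma$, the complement of $Q_\sigma$ is connected and non-empty. Thus
$H_1(Q_\sigma)=H_2(Q_\sigma)=0$, and $\chi(Q_\sigma)$ is the number of components of $Q_\sigma$. By (iii), $Q_\sigma$ is
connected when $\#\sigma\leq 3$.

For larger faces we use induction. Write $\sigma=\rho\sqcup\{x,y\}$ and pick $z\in\rho$. All intersections among
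$Q_x,Q_y,Q_z$ are acyclic, so their union is acyclic. Hence $Q_\rho\cup Q_x\cup Q_y\neq Q$. As $Q_\rho$ and $Q_x\cup Q_y$
are acyclic, the Mayer-Vietoris sequence shows that $H_1$ vanishes for their intersection
$Q_{\rho\cup x}\cup Q_{\rho\cup y}$. A second application shows that $Q_\sigma=Q_{\rho\cup x}\cap Q_{\rho\cup y}$ is
connected. So every $Q_\sigma$ is an acyclic subcomplex of $S^2$, and is therefore collapsible.

At a vertex of $Q_{\lambda(c)}$, at most $\dim c$ edges have labels containing $\lambda(c)$. Since $Q_{\lambda(c)}$ is a
connected proper subcomplex, it is just the closed cell $c$. Thus $\lambda$ is injective and reverses inclusions in both
directions. Also, the link of $\lambda(c)$ in $\Delta$ is $\{\emptyset\}$, two points or a cycle, according as $\dim c$ is
$0$, $1$ or $2$.

It remains to show that the link $L$ of any other non-empty face $\sigma$ is a PL ball. We use downward induction. If
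$\dim L=0$, then $Q_\sigma$ is one vertex and $L$ is a point. Otherwise, by induction, $L$ is a combinatorial manifold whose
interior faces are the sets $\lambda(c)\setminus\sigma$, $c\in Q_\sigma$. In the barycentric subdivision of $L$, their
barycentres span a copy of $Q_\sigma$, and the other barycentres span $\partial L$. Thus $L$ is a regular neighbourhood of
$Q_\sigma$ with a collar added. A regular neighbourhood of a collapsible polyhedron is a ball \cite[Chapter 3]{RS}.
\end{proof}

For a sequence $u=(u_1,\dots,u_{2a})$ of distinct elements, $a\geq 3$, put
\[
I_i=\{u_{i+1},\dots,u_{i+a}\}\ \ (0\leq i\leq a),\qquad
J_i=\{u_{a+i},\dots,u_{2a},u_1,\dots,u_i\}\ \ (1\leq i\leq a).
\]
We write unions by juxtaposition, and often name a vertex of $Q$ by its label. Let $*$ be an extra symbol.

\begin{definition}
{\rm A {\em filling of order $a$} on $u$ is an ordered pair of labelled discs of level $a$, with labels in
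$\{u_1,\dots,u_{2a},*\}$. Each disc has the boundary cycle $I_0*,\dots,I_a*,J_1,\dots,J_a$, and we require:
\begin{enumerate}[(F1)]
\item the cells whose labels contain $*$ are exactly those of the boundary path $I_0*,\dots,I_a*$;
\item each vertex whose label contains $u_i$ is joined to the boundary by edges whose labels contain $u_i$;
\item the two discs together have $a^2-a$ interior vertices and $a^2+a$ two-cells;
\item every three of the $u_i$ lie in a common label in one of the discs.
\end{enumerate}}
\end{definition}

\begin{example}\label{ex:three}
{\rm Here is a filling of order 3 on $(1,\dots,6)$. The boundary cycle is $123*$, $234*$, $345*$, $456*$, $1456$, $1256$,
$1236$. The table lists each 2-cell by its label and its cycle of vertices. An edge is labelled by the intersection of its
ends.
\[
\begin{array}{c|l||c|l}
\multicolumn{2}{c||}{\text{first disc}}&\multicolumn{2}{c}{\text{second disc}}\\ \hline
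34&2345,\ 234*,\ 345*&34&1346,\ 2346,\ 234*,\ 345*,\ 1345\\
45&2345,\ 345*,\ 456*,\ 1456,\ 1245&45&1345,\ 345*,\ 456*,\ 1456\\
15&1245,\ 1456,\ 1256&14&1346,\ 1345,\ 1456\\
25&2345,\ 1245,\ 1256,\ 2356&16&1346,\ 1456,\ 1256,\ 1236\\
26&2356,\ 1256,\ 1236&36&1346,\ 1236,\ 2346\\
23&2345,\ 2356,\ 1236,\ 123*,\ 234*&23&2346,\ 1236,\ 123*,\ 234*
\end{array}
\]
The interior vertices are $2345$, $2356$, $1245$ in the first disc and $1346$, $2346$, $1345$ in the second. Conditions
(F1)--(F3) can be read off. The triples in no boundary label are $124$, $134$, $135$, $235$, $245$, $246$, $346$ and $356$,
and each lies in an interior label. So (F4) holds.}
\end{example}

Take fillings of orders $a$ and $b$ on disjoint sequences $u$ and $v$, and write $I'_j,J'_j$ for the sets belonging to $v$.
We build a labelled sphere $Q(u,v)$ of level $a+b$. Take two rectangular grids of squares, with vertices
\[
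J_iI'_j\quad(1\leq i\leq a,\ 0\leq j\leq b)\qquad\text{and}\qquad I_iJ'_j\quad(0\leq i\leq a,\ 1\leq j\leq b).
\]
Join them, like the top and bottom of a box, by the four {\em corner edges}
\[
(J_1I'_0,\,I_aJ'_b),\quad (J_1I'_b,\,I_aJ'_1),\quad (J_aI'_b,\,I_0J'_1),\quad (J_aI'_0,\,I_0J'_b).
\]
Label each of these cells by the intersection of the labels of its vertices. The four sides of the box are the four discs
of the fillings, relabelled as follows. In the first $u$-disc, add $I'_0$ to all labels and put $*=v_{2b}$. In the second,
add $I'_b$ and put $*=v_1$. Likewise add $I_0$, with $*=u_{2a}$, in the first $v$-disc, and add $I_a$, with $*=u_1$, in the
second.

\begin{lemma}\label{lem:product}
The sphere $Q(u,v)$ satisfies the hypotheses of Lemma $\ref{lem:crit}$ with $D=a+b$. It has $D^2$ vertices and $D^2$
two-cells, and $\Delta(Q(u,v))$ is $3$-neighbourly on $2D$ vertices.
\end{lemma}

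\begin{proof}
We first check that the edges at a vertex drop distinct elements. This is clear at interior vertices of the discs and of
the grids. At $J_iI'_0$ or $J_iI'_b$, the edges dropping elements of $u$ all lie in one $u$-disc. At $J_iI'_j$ with
$0<j<b$, the grid edges in the $u$-direction drop $u_i$ (if $i>1$) and $u_{a+i}$ (if $i<a$). By (F1), the only other
possible edge dropping an element of $u$ lies in a $v$-disc, and drops $u_1$ (if $i=1$) or $u_{2a}$ (if $i=a$). The edges at
$I_iJ'_j$ dropping elements of $u$ are handled in the same way, and those dropping elements of $v$ by symmetry.

By (F3),
\begin{align*}
z_0&=a(b+1)+b(a+1)+(a^2-a)+(b^2-b)=D^2,\\
z_2&=(a-1)b+a(b-1)+(a^2+a)+(b^2+b)=D^2.
\end{align*}
Every two elements of $u$ lie in some $I_i$ or $J_i$, and every element of $v$ lies in some $J'_j$ and in some $I'_j$. With
(F4) and symmetry, this gives 3-neighbourliness. So (iii) follows from \eqref{eq:N2}.

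An element $x$ of $u$ lies in consecutive terms of the cyclic sequence $I_0,\dots,I_a,J_1,\dots,J_a$. Hence the grid
vertices containing $x$ form two rectangles, joined by a corner edge whose label contains $x$. The remaining vertices of
$Q_x$ are joined to these by (F2) in the $u$-discs, and by (F1) in the $v$-discs. This proves (i).

An element of $u$ and an element of $v$ are both absent from the label of some corner edge. Any two elements of $u$ are both
absent from one of the sets $I_i$, $J_i\cap J_{i+1}$, $I_{i-1}\cap I_i$, and each of these is the $u$-part of a label. This
proves (ii).
\end{proof}

\begin{lemma}\label{lem:fillings}
There is a filling of every odd order $a\geq 3$.
\end{lemma}

\begin{proof}
Given a filling of order $a$ on $u$, we construct one of order $\hat a=a+2$. Let $v$ carry the filling of Example
\ref{ex:three}, and put $Q=Q(u,v)$, $s=v_3$, $t=v_5$. Let $\hat I_i,\hat J_i$ be the sets belonging to the sequence
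\[
\hat u=(v_1,u_{a+1},\dots,u_{2a},v_4,u_1,\dots,u_a,v_2,v_6).
\]
The sets $\hat I_0,\dots,\hat I_{\hat a}$ are $I_av_1v_4$, then $J_iv_4$ $(1\leq i\leq a)$, then $I_0v_2v_4$ and
$I_0v_2v_6$. From the table, the vertices of $Q$ containing both $s$ and $t$ are exactly the $st\hat I_i$. The sets
$\hat J_1,\dots,\hat J_{\hat a}$ are $I_iv_1v_2v_6$ $(0\leq i\leq a)$ and $I_av_1v_4v_6$. So all the sets $s\hat J_i$ and
$t\hat J_i$ are vertices of $Q$.

It follows that the link of $\hat J_i\cap\hat J_{i+1}$ in $\Delta(Q)$ contains a 4-cycle, and the links of $\hat I_0$ and
$\hat I_{\hat a}$ contain 3-cycles. By Lemma \ref{lem:crit}, these faces label $\hat a-1$ squares and two triangles of $Q$,
which together form a disc. The complementary disc is cut by the path $st\hat I_0,\dots,st\hat I_{\hat a}$ into two discs.
One of them is bounded by this path and $s\hat J_1,\dots,s\hat J_{\hat a}$. The acyclic complex $Q_s$ contains this boundary
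cycle, and contains none of the squares and triangles. So it contains that disc. Similarly $Q_t$ contains the other disc.

Delete $s$ from the labels of the first disc and rename $t$ as $*$. Do the same in the second disc with $s$ and $t$
interchanged. Then (F1) holds since $Q_{st}$ is the above path, and (F2) holds since every $Q_x$ is connected. Every vertex
of $Q$ lies in one of the two discs, so 3-neighbourliness gives (F4). Finally, the discs have
$(\hat a+1)^2-(3\hat a+1)$ interior vertices and $(\hat a+1)^2-(\hat a+1)$ two-cells, which is (F3).
\end{proof}

Part (c) of the next result is needed only in Section 6.

\begin{proposition}\label{prop:Delta}
For every $d\geq 5$ there is a connected combinatorial $(d+1)$-manifold $\Delta$ with boundary such that
\begin{enumerate}[{\rm (a)}]
\item every face of codimension at least three lies in $\partial\Delta$;
\item the graph of $\Delta$ is chordal, and each of its $3$-cycles bounds a triangle of $\Delta$;
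\item there is an interior face $\tau$ of codimension two whose link is the boundary of a triangle $T=\{c_1,c_2,c_3\}$, and
there are distinct $x_1,x_2,x_3\in\tau$, such that the set $O$ of pairs $(x,c)\in\tau\times T$ for which
$(\tau\cup T)\setminus\{x,c\}$ is an interior face is either $\{(x_1,c_j):1\leq j\leq 3\}$ or
$\{(x_i,c_j):1\leq i\leq j\leq 3\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Case 1: $d$ is odd.} Let $\Delta=\Delta(Q(u,v))$, where $u$ has order $a=d-2$ and $v$ carries the filling of Example
\ref{ex:three}. Then (a) and (b) follow from Lemmas \ref{lem:crit} and \ref{lem:product}. For (c) use the triangle $26$ of
the first $v$-disc. Thus $\tau=I_0v_2v_6$ and $(c_1,c_2,c_3)=(v_1,v_5,v_3)$. The edges leaving this triangle drop $v_6$ at
the vertex $2356$; they drop $v_6,u_1$ at $1236$; and they drop $v_6,u_1,v_2$ at $1256$. So (c) holds with
$(x_1,x_2,x_3)=(v_6,u_1,v_2)$.

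\smallskip\noindent{\em Case 2: $d$ is even.} Write $d=a+b$ with $a,b\geq 3$ odd and $a-b\in\{0,2\}$, and let $Q=Q(u,v)$.
This has level $d$. We raise the level by one, working along a cycle $Z=(Z_t)_{t\in\ZZ_{2d}}$ in $Q$.

The cycle runs through the first grid from $Z_0=J_1I'_0$ to $Z_{d-1}=J_aI'_b$, along a corner edge to $Z_d=I_0J'_1$, through
the second grid to $Z_{-1}=I_aJ'_b$, and along a corner edge to $Z_0$. Write $\mathsf u$ for a step raising the unprimed
index and $\mathsf v$ for one raising the primed index. If $a=b$, the two grid paths are
$(\mathsf{vu})^{b-1}\mathsf v$ and $(\mathsf{uv})^{b-1}\mathsf u$. If $a=b+2$, they are $(\mathsf{uv})^b\mathsf u$ and
$\mathsf u(\mathsf{uv})^{b-1}\mathsf{uu}$. Let $y_t$ be the element of $Z_t\setminus Z_{t-1}$. In the two cases,
$y_0,\dots,y_{2d-1}$ is respectively
\begin{align*}
&u_1,v_{b+1},u_2,v_{b+2},\dots,u_a,v_{2b},\ \ v_1,u_{a+1},v_2,u_{a+2},\dots,v_b,u_{2a};\\
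&u_1,u_2,v_{b+1},u_3,\dots,v_{2b},u_a,\ \ v_1,u_{a+1},u_{a+2},v_2,u_{a+3},\dots,v_b,u_{2a-1},u_{2a}.
\end{align*}
From this one reads off that $Z_t=\{y_{t-d},\dots,y_t\}$, with two exceptions when $a=b+2$: $Z_1$ contains $y_d$ in place
of $y_{d+1}$, and $Z_{-1}$ contains $y_{d-2}$ in place of $y_{d-1}$. In both cases, every two elements of $u\cup v$ lie in a
common $Z_t$.

Let $\Theta=\{1,\dots,d-2\}\cup\{d,-1\}$. For $t\in\Theta$, let $\pi_t$ be the pair of elements dropped at $Z_t$ by the two
edges of $Z$. Then $\pi_t=\{y_t,y_{t+d}\}$, except that $\pi_1=\{y_1,y_d\}$ and $\pi_{-1}=\{y_{-1},y_{d-2}\}$ when $a=b+2$.
Therefore the $d$ pairs $\pi_t$ are distinct, and $\pi_t\subset Z_{t+d}$. Moreover, on one side of $Z$ there is no further
edge at $Z_t$. For $1\leq t\leq d-2$ this is because $Z$ turns around a square of the grid. For $t=d,-1$ it follows from
(F1), since $Z_t$ is the vertex $I_0*$ or $I_a*$ of a $u$-disc whose boundary $Z$ follows there.

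Cut $Q$ along $Z$ into two closed discs. Add a new element $w^+$ to all labels in one disc, and $w^-$ to all labels in the
other. Rejoin the discs by a ring of $2d$ squares, in which the edge from $Z_tw^+$ to $Z_tw^-$ has label $Z_t$, and each
square has the label of the corresponding edge of $Z$. This gives a labelled sphere $Q'$ of level $D=d+1$, with
$z_0=z_2=d^2+2d=D^2-1$. The complex $\Delta(Q')$ has $2D$ vertices. It contains all pairs and triples except those
containing $\{w^+,w^-\}$. By \eqref{eq:N2},
\begin{equation}\label{eq:defect}
f_0=N_1,\qquad f_1=N_2,\qquad f_2=\binom{2D}{3}-(2D-2)=N_3-d .
\end{equation}

For each $t\in\Theta$, one of the vertices $Z_tw^{\pm}$ has degree three in $Q'$. Choose such a vertex $\varphi_t$. Its edges
drop the elements of $T_t=\pi_t\cup w^{\pm}$, with the same sign. Truncate this vertex, that is, replace it by a triangular
cell. With a new element $w_t$, label this cell $(\varphi_t\setminus T_t)\cup w_t$. Label its vertex on the old edge
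dropping $c$ by $(\varphi_t\setminus c)\cup w_t$, and label its edges by intersections. Let $Q''$ be the resulting labelled
sphere, and put $\Delta=\Delta(Q'')$.

The only triple which the truncation at $t$ could remove is $T_t$. It survives, as it lies in $Z_{t+d}w^\pm$ and the $T_t$
are distinct. The new pairs and triples consist of $w_t$ and one or two elements of $\varphi_t$, and all of these occur. So
each truncation increases $(f_0,f_1,f_2)$ by $\bigl(1,D+1,\binom{D+1}{2}\bigr)$. It increases $z_0$ by two and $z_2$ by one.
By \eqref{eq:N}, it increases $(N_1,N_2,N_3)$ by $\bigl(1,D+1,\binom{D+1}{2}-1\bigr)$. There are $d$ truncations, so
\eqref{eq:defect} shows that $Q''$ satisfies (iii) of Lemma \ref{lem:crit}.

Inserting the ring and truncating both keep every $Q_x$ connected, and the new elements occupy discs. So (i) holds. For
(ii), two elements of $u\cup v$ are absent from some 2-cell of $Q$, and this cell persists. Each element of $u\cup v$ is
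absent from some square of the ring, and these squares contain none of the new elements. So Lemma \ref{lem:crit} applies and
gives (a).

Order the vertices of $\Delta$ with $u\cup v$ first, then $w^+,w^-$, then the $w_t$. The earlier neighbours of each vertex
form a clique, so the graph is chordal. The triples listed above include all its 3-cycles. This is (b). Finally, take for
$\tau$ the label of one of the new triangular cells. The three edges leaving it all drop $w_t$, so (c) holds with $x_1=w_t$.
\end{proof}

The next argument is close to Bagchi's tightness criterion \cite{Ba}.

\begin{corollary}\label{cor:P}
With $\Delta$ as in Proposition $\ref{prop:Delta}$, the closed $d$-manifold $P=\partial\Delta$ is connected, orientable and
semi-tight.
\end{corollary}

\begin{proof}
In a chordal graph, every cycle is a sum of 3-cycles on its own vertices. So (b) gives $H_1(\Delta[A];\ZZ)=0$ for all $A$.
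In particular $\Delta$, and hence $P$, is orientable. By (a), $P$ and $\Delta$ have the same $(d-2)$-skeleton. Thus $P$ is
connected, and $H_i(P[A])=H_i(\Delta[A])$ for $i\leq d-3$. This gives injectivity in degree $1$, and then in degree $d-2$ by
Lemma \ref{lem:dual}. Let $2\leq i\leq d-3$, and let $B$ be the complement of $A$. By Lefschetz duality,
\[
H_{i+1}(\Delta,\Delta[A])\cong H^{d-i}(\Delta[B],P[B])=0,
\]
because $\Delta$ has no interior face of dimension $\leq d-2$. So $H_i(\Delta[A])\to H_i(\Delta)$ is injective.
\end{proof}

\begin{remark}
{\rm By the nerve theorem, $\Delta$ is homotopy equivalent to $S^2$. So $H_2(P;\ZZ)=\ZZ$, and $P$ is not stacked. For odd
$d$, the manifold $P$ is 3-neighbourly and tight, and has $2d+2$ vertices. For comparison, the centrally symmetric
triangulations of $S^2\times S^{d-2}$ by Klee and Novik \cite{KN} have $2d+4$ vertices.}
\end{remark}

\section{Dimensions four and higher}

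\begin{proposition}\label{prop:cheap}
For every $d\geq 4$ there are homeomorphic, orientable, connected, closed combinatorial $d$-manifolds $Y$ and $Y'$ such that
$Y$ is semi-tight and $g_2(Y')<g_2(Y)$. For $d=4$, we may take $Y'$ to be semi-tight as well.
\end{proposition}

\begin{proof}
Let $d=4$. The complex projective plane and the K3 surface have 3-neighbourly combinatorial triangulations $\mathbb{CP}^2_9$
and $K3_{16}$, on 9 and 16 vertices \cite{KB,CK}. Their induced subcomplexes have $H_1=0$, so both are semi-tight by Lemma
\ref{lem:dual}. By \eqref{eq:nonedges}, they have $g_2=6$ and $g_2=55$. The simply connected PL manifold
$Y'=K3_{16}\#\mathbb{CP}^2_9$ has an odd indefinite intersection form of rank 23. Such a form is diagonal. By Freedman's
theorem \cite{Fr}, $Y'$ is homeomorphic to a connected sum $Y$ of 23 suitably oriented copies of $\mathbb{CP}^2_9$. Both are
semi-tight by Lemma \ref{lem:semi}, and $g_2(Y')=61<138=g_2(Y)$.

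Now let $d\geq 5$. Take $\Delta,\tau,T,O$ from Proposition \ref{prop:Delta}, and put $P=\partial\Delta$ and
$W=\tau\cup T$. The facets of the $d$-sphere $\partial\tau\ast\partial T$ are the sets $W\setminus\{x,c\}$, with
$(x,c)\in\tau\times T$. For any total orders on $\tau$ and $T$, every linear extension of the product order is a shelling.
Order $\tau$ beginning with $x_1,x_2,x_3$, and order $T$ as $c_3,c_2,c_1$. Then $O$ is an order ideal, and its complement is
an ideal for the reversed orders. So $O$ and its complement span $d$-balls $B$ and $B'$ with a common boundary. By the
definition of $O$, we have $B'\subset P$. Let $P^\circ$ be $P$ with the interior of $B'$ removed. Since $\tau\notin P$,
\begin{equation}\label{eq:W}
\text{every face of $P^\circ$ inside $W$ either contains $T$ or belongs to $B$.}
\end{equation}

Let $C$ be the boundary of the cyclic 4-polytope on $\ZZ_7$, whose facets are the 4-sets $\{i,i+1,j,j+1\}$. Let $\sigma$ be
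a set of $d-2\geq 3$ further vertices, and let $X_0=\partial\sigma\ast C$. This is a neighbourly $d$-sphere on $d+5$
vertices, so $g_2(X_0)=6$. The link of the edge $\{j,j+2\}$ in $C$ is the boundary of $T_j=\{j-1,j+1,j+3\}$. The seven sets
$T_j$ are distinct, and none is a face of $X_0$.

Choose $\xi_j\in\sigma$, $j\in\ZZ_7$, with $\xi_j\neq\xi_{j+1}$ for all $j$. Take seven copies $P_j^\circ$ of $P^\circ$. In
the $j$-th copy, identify $\tau$ with $\sigma\cup\{j,j+2\}$ and $T$ with $T_j$, so that
\[
x_1=\xi_j,\qquad x_3=\xi_{j+1},\qquad x_2\in\sigma,\qquad (c_1,c_2,c_3)=(j+3,\,j-1,\,j+1).
\]
All other vertices of $P_j^\circ$ are new. Then $B$ becomes a subcomplex $B_j$ of $X_0$, whose facets are among
\begin{align*}
(\sigma\setminus x)&\cup\{j-1,j,j+1,j+2\}, & x&=x_1,\\
(\sigma\setminus x)&\cup\{j,j+1,j+2,j+3\}, & x&\in\{x_1,x_2\},\\
(\sigma\setminus x)&\cup\{j-1,j,j+2,j+3\}, & x&\in\{x_1,x_2,x_3\}.
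\end{align*}
A common facet of two of these balls would have to be of the second type for some $j$ and of the first type for $j+1$. This
is excluded, since $\xi_{j+1}$ is the element $x_3$ of the $j$-th copy. So the $B_j$ have no facet in common.

For $j=0,\dots,6$ in turn, remove the interior of $B_j$ and insert $P_j^\circ$. We claim that $P_j^\circ$ meets the rest of
the current complex exactly in $\partial B_j$. By \eqref{eq:W}, it suffices to see that $T_j$ is not already a face. It is
not a face of $X_0$. If it were a face of $P_i^\circ$ with $i\neq j$, then \eqref{eq:W} would put it in $B_i\subset X_0$.
This proves the claim. Hence the result $Y'$ triangulates a connected sum of seven copies of $|P|$, with certain
orientations.

No vertex of $X_0$ is lost, since each lies in more than six facets. The set $W$ has $d+3$ elements and spans a complete
graph in $P$. So each insertion adds $f_0(P)-(d+3)$ vertices and at most $f_1(P)-\binom{d+3}{2}$ edges. It therefore
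increases $g_2$ by at most $g_2(P)-1$, and
\[
g_2(Y')\leq 6+7\bigl(g_2(P)-1\bigr)=7g_2(P)-1.
\]
Let $Y$ be an ordinary connected sum of seven copies of $P$, with the same orientations. Then $g_2(Y)=7g_2(P)$, and $Y$ is
semi-tight by Corollary \ref{cor:P} and Lemma \ref{lem:semi}.
\end{proof}

We can now prove the second main result.

\begin{theorem}\label{thm:main}
For every $d\geq 4$ there is $c_d>0$ with the following property. For infinitely many $n$, there is a closed, orientable
$d$-manifold which has an $n$-vertex triangulation that is tight with respect to every field, and also a triangulation with
at most $(1-c_d)n$ vertices. For $d=4$, the second triangulation can be chosen to be tight with respect to every field as
well.
\end{theorem}

\begin{proof}
Take $Y$ and $Y'$ from Proposition \ref{prop:cheap}, with corresponding orientations, and put $s=g_2(Y)-g_2(Y')>0$. Let
$\varepsilon$ serve for both manifolds in Theorem \ref{thm:complete}. Fix $\kappa>0$ small in terms of $\varepsilon$. For a
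large integer $N$, put
\[
n=k+2hsN,\qquad n'=k+2hs\lceil(1-\kappa)N\rceil,\qquad
\ell=\frac1s\left[\binom{n-k}{2}-\binom{n'-k}{2}\right].
\]
Both binomial coefficients are multiples of $hs$, so $\ell$ is a multiple of $h$. Also
$\ell\leq\kappa n^2\leq\varepsilon n'^2$, and
\[
\binom{n-k}{2}-\ell g_2(Y)=\binom{n'-k}{2}-\ell g_2(Y')=h\beta
\]
for an integer $\beta$. Apply Theorem \ref{thm:complete} to $(Y,n,\ell)$ and to $(Y',n',\ell)$. We obtain neighbourly
triangulations $X$ and $X'$ of the same manifold $|Y|^{\#\ell}\#(S^{d-1}\times S^1)^{\#\beta}$, with $n$ and
$n'\leq(1-\kappa/2)n$ vertices. By Lemma \ref{lem:semi}, $X$ is tight with respect to every field. When $d=4$, so is $X'$.
\end{proof}

Together with Proposition \ref{prop:BDS}, this gives:

\begin{corollary}
For any field $\FF$, the K\"uhnel-Lutz conjecture holds for $\FF$-tight, closed, triangulated $d$-manifolds if and only if
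$d\leq 3$.
\end{corollary}

\end{document}
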